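\documentclass[a4paper, 12pt, notitlepage]{amsart}
\usepackage{amssymb, amsmath, amsthm, mathrsfs}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{Prob}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sF}{\mathscr{F}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Dislocations on a disordered substrate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
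We prove that the ground state of the two-dimensional discrete Gaussian surface on a disordered substrate is unstable to dislocations, as predicted by Zeng, Leath and Fisher. In a box of radius $L$ the best placed dislocation has energy $-(\frac{\sqrt2}{3\pi}+o(1))(\log L)^{3/2}$, which gives a sharp threshold for the core energy. We also determine the law of the defect lines and domain walls of the model: they are exactly loop-erased random walks. The proofs construct a uniform spanning tree from the ground state.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Dislocations in the ground state}
Let $V=\{-L,\dots,L\}^2$, and let $\sG_L$ be the plane graph obtained from $\Z^2$ by merging all vertices outside $V$ into one \emph{sink} $\partial$ and deleting loops. Give the faces $z$ of $\sG_L$ independent \emph{substrate heights} $a_z$, uniform on $[0,1)$. A \emph{surface} has height $\phi_z+a_z$ over $z$, where $\phi_z\in\Z$. For an oriented edge $e$ write
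\[
b(e)=a_{\mathrm{left}(e)}-a_{\mathrm{right}(e)},\qquad k(e)=\phi_{\mathrm{left}(e)}-\phi_{\mathrm{right}(e)}.
\]
The elastic energy of the surface is
\begin{equation}\label{energy}
H(k)=\frac12\sum_e\big(k(e)+b(e)\big)^2,
\end{equation}
with each edge counted once. This is a standard lattice model of a randomly pinned elastic medium \cite{TD90,SKSR09}.

An integer flow $k$ comes from a surface exactly when its net outflow $\dv k(x)$ vanishes at every $x\in V$. A vertex with $\dv k(x)\ne0$ is a \emph{dislocation}. Charging a \emph{core energy} $\mu\geq0$ for dislocations gives a model on all integer flows,
\[
H_\mu(k)=H(k)+\mu\sum_{x\in V}|\dv k(x)|.
\]
The elastic energy of a single unpaired dislocation at $x$ is
\[
W(x)=\min_{\dv k=\one_x}H(k)-\min_{\dv k=0}H(k).
\]

Without disorder, $W(0)$ is positive and of order $\log L$. It is natural to ask whether the dislocation-free phase, known as the \emph{Bragg glass}, survives when a dislocation may choose its position in the disorder. Zeng, Leath and Fisher \cite{ZLF99} predicted that in two dimensions it does not, and that the optimal energy is negative of order $(\log L)^{3/2}$. Our first theorem proves this and finds the constant.

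\begin{theorem}\label{dislocation_theorem}
Let $\gamma=\frac{\sqrt2}{3\pi}=0.1500\ldots$. The following hold as $L\to\infty$.
\begin{enumerate}
\item $(\log L)^{-3/2}\min_{x\in V}W(x)\to-\gamma$ in probability.
\item Fix $\epsilon>0$. If $\mu\le(\gamma-\epsilon)(\log L)^{3/2}$, then with probability $1-o(1)$ every minimizer of $H_\mu$ has a dislocation. If $\mu\ge(\gamma+\epsilon)(\log L)^{3/2}$, then with probability $1-o(1)$ no minimizer has one.
\item $4\pi W(0)/\log L$ converges in law to a normal variable with mean $1$ and variance $1$.
\end{enumerate}
\end{theorem}

Thus no fixed core energy keeps dislocations out. For large $\mu$ they first enter at the scale $\log L\sim(\mu/\gamma)^{2/3}$. The theorem concerns zero temperature, and it does not describe the arrangement of the dislocations beyond the threshold.

\subsection{Defect lines and domain walls}\label{lines_intro}
The second result holds on any finite connected loopless multigraph with vertex set $V\cup\{\partial\}$. A \emph{circulation} is a flow with zero divergence. Let $\sS$ be a finite family of integer circulations which spans the space of real circulations, and set
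\begin{equation}\label{disorder}
b=\sum_{C\in\sS}a_C\,C,\qquad a_C\text{ independent and uniform on }[0,1).
\end{equation}
Define $H$ and $W$ as before, with divergences prescribed on $V$. The face boundaries of $\sG_L$ give the model above. The plaquettes of a box in $\Z^3$ give the strongly screened vortex glass \cite{BY95,KR98}.

\begin{theorem}\label{line_theorem}
Almost surely $H$ has a unique minimizer $k_\partial$ among integer circulations and, for each $x\in V$, a unique minimizer $k_x$ among integer flows with divergence $\one_x$. The difference $k_x-k_\partial$ is the unit flow along a simple path from $x$ to $\partial$. These paths are the branches of one spanning tree $T$, and $T$ is uniformly distributed.
\end{theorem}

We call this path the \emph{defect line} of $x$. Domain walls are a special case. Let $D$ be a union of unit squares bounded by a simple closed lattice curve, and let $I$ be an arc of the curve between distinct vertices $x$ and $y$. Put a substrate on the squares of $D$. Let $\phi^0$ be the ground state with height $0$ across every boundary edge, and let $\phi^1$ be the ground state when the height across the edges of $I$ is raised to $1$.

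\begin{corollary}\label{wall_corollary}
\begin{enumerate}
\item In $\sG_L$ the defect line of the origin has expected length $L^{5/4+o(1)}$. Reversed and scaled by $1/L$, it converges in law to radial $\SLE_2$ in $[-1,1]^2$, started from harmonic measure.
\item The function $\phi^1-\phi^0$ is the indicator of the region between $I$ and a simple path from $x$ to $y$. This path, the \emph{domain wall}, is distributed as the loop erasure of simple random walk from $x$ to $y$ on the vertices and edges of $D$. The probability that a square lies in the region is the discrete harmonic function on squares with boundary values $\one_I$.
\end{enumerate}
\end{corollary}

This accounts for a puzzling observation of Schwarz, Karrenbauer, Schehr and Rieger \cite{SKSR09}. Their simulated walls have dimension $1.25$, which is the dimension of $\SLE_2$, yet they obey the left passage formula \cite{S01} of $\SLE_4$. That formula is the harmonic measure of the arc. The wall is a loop-erased walk which is reflected, rather than killed, at the boundary, and for such a walk the harmonic formula is exact.

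\subsection{Discussion of method}
Hough, Jerison and Levine \cite[Section 4]{HJL19} study a random sandpile by pairing it with a function $\xi$ that is \emph{harmonic modulo 1}, meaning that $\Delta\xi$ is integer valued. Toppling changes the pairing by an integer. Its characteristic function in the final state can therefore be computed from the independent initial data, with no knowledge of the topplings performed.

A similar invariance holds in energy minimization. Regard the Laplacian $\Delta(\phi+a)$, taken on the graph of faces, as a sandpile with real heights. Lowering $\phi_z$ by one topples the face $z$, so the ground state is reached by an unknown set of topplings. For $\xi$ harmonic modulo 1,
\[
\langle\xi,\Delta(\phi+a)\rangle\equiv\langle\Delta\xi,a\rangle \pmod 1 .
\]
The characteristic function of the right side vanishes unless $\xi$ is constant. In our setting these invariants determine the law of the ground state completely: it is uniform on a fundamental domain for toppling. That domain splits into parallelepipeds, one for each spanning tree. Each is a fundamental cell for the lattice of functions harmonic modulo 1, so all have the same volume. On the cell of $T$ the defect lines turn out to be the branches of $T$, which proves Theorem \ref{line_theorem}.

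The same construction expresses $W(x)$, up to lower order terms, as minus the centered sum of the Green's function $G(x,\cdot)$ over the edges of $T$. Edge correlations in $T$ are squares of second differences of $G$ and decay like $|w|^{-4}$ at separation $w$. The sum $\sum_w|w|^{-4}|w|^2$ diverges logarithmically, and as a result the scales between $e^u$ and $e^{u+du}$ contribute variance $u\,du/8\pi^2$ to $W(x)$. They also offer $e^{2\,du}$ choices of position. Optimizing one scale at a time gains
\[
\int_0^{\log L}\sqrt{2\cdot2\cdot\frac{u}{8\pi^2}}\,du=\gamma(\log L)^{3/2}.
\]
To make this rigorous we prove a Gaussian estimate for Laplace transforms, valid well into the range of moderate deviations. A second moment argument then finds a good position with small probability, and negative association of the tree raises the probability to $1-o(1)$.

\subsection{Historical review}
The model belongs to the class introduced by Cardy and Ostlund \cite{CO82}, and was proposed for crystal surfaces by Toner and DiVincenzo \cite{TD90}. The name Bragg glass is due to Giamarchi and Le Doussal \cite{GL95}. The planar instability was argued in \cite{ZLF99,LG00} from renormalization group calculations and, in \cite{ZLF99}, from simulations of a related loop model. Pfeiffer and Rieger \cite{PR00} simulated dislocations on a disordered substrate, and Middleton \cite{M00} measured the dimension $1.25$ for defect lines.

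The closest rigorous results that we know of concern heights. Garban and Sep\'ulveda \cite{GS20} prove logarithmic delocalization at high temperature for every substrate. Dembin, Elboim, Hadas and Peled \cite{DEHP24} bound the height of ground states in periodic environments. We know of no earlier proof that $\min W\to-\infty$, and of no earlier identification of the law of the walls.

The decomposition of the torus of circulations into cells indexed by spanning trees is known in tropical geometry. See An, Baker, Kuperberg and Shokrieh \cite{ABKS14} and, for the Voronoi cell used here, de Jong and Shokrieh \cite{dJS18}. We include a short proof, which also identifies the tree with the defect lines. The optimization over scales is that of a branching random walk with decreasing variances \cite{BK04,FZ12}, and our second moment argument follows Kistler's scheme \cite{K15}.

\subsection*{Organization}
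Section \ref{background_section} collects notation and facts about the Green's function and spanning trees. Section \ref{invariant_section} proves Theorem \ref{line_theorem} and Corollary \ref{wall_corollary}. Section \ref{statistics_section} estimates linear statistics of the tree, and Section \ref{proof_section} proves Theorem \ref{dislocation_theorem}. Appendix \ref{variance_appendix} evaluates a variance.

\section{Flows and conventions}\label{background_section}
Both $A\ll B$ and $A=O(B)$ mean $|A|\le CB$, with subscripts recording what $C$ depends on. We abbreviate $n=\log L$. An event holds \emph{with high probability} if its probability tends to $1$ as $L\to\infty$. Euclidean length is written $|\cdot|$, the operator norm $\|\cdot\|$, and the Hilbert--Schmidt norm $\|\cdot\|_{\HS}$.

Orient each edge $e\in E$ from $e^-$ to $e^+$. A flow is an element of $\R^E$, and it changes sign when an edge is reversed. Functions on $V$ are extended by $0$ to $\partial$. Set $\nabla g(e)=g(e^-)-g(e^+)$, so that $\langle\nabla g,k\rangle=\langle g,\dv k\rangle$. The Laplacian $\Delta=\dv\nabla$ on $V$ has inverse $G$, and $G_x=G(x,\cdot)$ satisfies $\|\nabla G_x\|_2^2=G(x,x)$.

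Let $\sC$ be the space of circulations. The operator $Y=\nabla G\dv$ is the orthogonal projection onto gradients, and $P=1-Y$ is the orthogonal projection onto $\sC$.

\subsection{The Green's function}
On $\sG_L$ we identify edges with their midpoints in $\R^2$, and put $\delta(x)=L+1-\|x\|_\infty$.

\begin{lemma}\label{green_lemma}
The following hold on $\sG_L$, with $\delta=\delta(x)$.
\begin{enumerate}
\item $Y(e,e')\ll(1+|e-e'|)^{-2}$ for all edges $e,e'$.
\item If $e,e'$ are within distance $\delta/2$ of $x$ and parallel to the axes $p,q$, and $w=e'-e\neq0$, then
\[
Y(e,e')=\pm\tfrac1{2\pi}\partial_p\partial_q\log|w|+O(|w|^{-3}+\delta^{-2}).
\]
\item $G_x(u)\ll1$ for $|u-x|\ge\delta/8$. For $|u-x|\le\delta/2$, the function $G_x(u)-\frac1{2\pi}\log\frac{\delta}{\max(1,|u-x|)}$ is $O(1)$, and its increments along edges are $O((1+|u-x|)^{-2}+\delta^{-1})$.
\end{enumerate}
\end{lemma}

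\begin{proof}
By the method of images, $G(u,v)$ is a signed sum of four values of the Green's function of the torus of side $4L+4$. Each image of $v$ is at torus distance at least $|u-v|$ from $u$. Second differences of the torus Green's function at $w$ are $O((1+|w|)^{-2})$ by \cite[Lemma 7]{HJL19}, which gives (1).

Write $G(u,v)=G_{\Z^2}(u-v)+h(u,v)$. Here $G_{\Z^2}(w)=-\frac1{2\pi}\log|w|+\text{const}+O(|w|^{-2})$, and its second differences match the second derivatives of the main term up to $O(|w|^{-3})$; see \cite[Theorem 6 and Lemma 12]{HJL19}. The function $h$ is harmonic in each variable.

Suppose $u,v$ lie within $3\delta/4$ of $x$. The maximum principle gives $h(u,v)\ge\frac1{2\pi}\log\delta-O(1)$. Comparison with the Green's function of the half plane bounded by the side nearest to $x$ gives the matching upper bound, and also the first claim of (3). The interior difference estimate for harmonic functions \cite[Section 6.3]{LL10} now shows that, within $\delta/2$ of $x$, first differences of $h$ are $O(\delta^{-1})$ and mixed second differences are $O(\delta^{-2})$. This gives (2) and the rest of (3).
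\end{proof}

\subsection{Spanning trees}
We use three classical facts about the uniform spanning tree $T$ of a finite graph. All are in \cite[Chapter 4]{LP16}.
\begin{enumerate}
\item[(T1)] The branch from $x$ to $\partial$ is distributed as loop-erased random walk. The mean of the unit flow along it is $\nabla G_x$.
\item[(T2)] (Burton--Pemantle.) Weight each tree by $\prod_{e\in T}c(e)$, where $c>0$. The edges of $T$ then form a determinantal process whose kernel is the orthogonal projection onto $\{\sqrt c\,\nabla g\}$. For $c\equiv1$ the kernel is $Y$.
\item[(T3)] (Feder--Mihail.) If $A_1,\dots,A_M$ are decreasing events which depend on disjoint sets of edges, then $\Prob(\bigcap A_i)\le\prod\Prob(A_i)$.
\end{enumerate}
For $f:E\to\R$ define the centered linear statistic
\[
S(f)=\sum_{e}f(e)\big(\one\{e\in T\}-\Prob(e\in T)\big).
\]
By (T2),
\begin{equation}\label{covariance}
\Cov(S(f),S(f'))=\frac12\sum_{e,e'}Y(e,e')^2\big(f(e)-f(e')\big)\big(f'(e)-f'(e')\big).
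\end{equation}

\section{Invariants modulo 1 and defect lines}\label{invariant_section}
In this section the graph is arbitrary and $b$ is given by \eqref{disorder}. Let $\Lambda=\sC\cap\Z^E$, and let
\[
\Lambda^*=\{c\in\sC:\langle c,m\rangle\in\Z\text{ for all }m\in\Lambda\}
\]
be the dual lattice. On a plane graph, every circulation has the form $c(e)=\xi_{\mathrm{left}(e)}-\xi_{\mathrm{right}(e)}$, and its pairing with the boundary of a face $z$ is the Laplacian of $\xi$ at $z$. So $\Lambda^*$ is the lattice of functions on faces that are harmonic modulo 1, taken up to constants. In general $\Lambda^*/\Lambda$ is isomorphic to the sandpile group, and its order is the number of spanning trees \cite{BHN97}.

\begin{lemma}\label{invariant_lemma}
The class of $b$ is uniformly distributed on the torus $\sC/\Lambda$.
\end{lemma}

\begin{proof}
The characters of the torus are indexed by $c\in\Lambda^*$. By independence,
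\[
\E\big[e^{2\pi i\langle c,b\rangle}\big]=\prod_{C\in\sS}\E\big[e^{2\pi i\langle c,C\rangle a_C}\big].
\]
The numbers $\langle c,C\rangle$ are integers. If $c\neq0$ then one of them is nonzero, because $\sS$ spans $\sC$, and the corresponding factor vanishes.
\end{proof}

For a spanning tree $T$, let $\Omega_T$ be the set of flows $\omega$ that equal $\frac12$ on each edge of $T$, oriented toward $\partial$, and satisfy $|\omega(e)|<\frac12$ for $e\notin T$. The \emph{cell} of $T$ is the set $-P\Omega_T\subset\sC$.

\begin{lemma}\label{cell_lemma}
Let $\omega\in\Omega_T$, $J=-P\omega$ and $U=G\dv\omega$. Every integer flow $m$ satisfies
\begin{equation}\label{certificate}
\tfrac12\|J+m\|_2^2-\tfrac12\|J\|_2^2\ge\langle U,\dv m\rangle.
\end{equation}
If $\dv m=0$, equality holds exactly for $m=0$. If $\dv m=\one_x$, equality holds exactly for the unit flow along the branch of $T$ from $x$ to $\partial$.
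\end{lemma}

\begin{proof}
Since $J=\nabla U-\omega$, the left side of \eqref{certificate} equals
\[
\langle U,\dv m\rangle+\sum_e\Big(\tfrac12m(e)^2-\omega(e)m(e)\Big).
\]
Each summand is nonnegative, as $m(e)\in\Z$ and $|\omega(e)|\le\frac12$. It vanishes exactly when $m(e)=0$, or when $e\in T$ and $m$ sends one unit along $e$ toward $\partial$. A flow supported on a tree is determined by its divergence, and this gives the cases of equality.
\end{proof}

\begin{proposition}\label{coupling_proposition}
Almost surely there is a unique pair $(T,\omega)$ with $\omega\in\Omega_T$ and $-P\omega\in b+\Lambda$. The tree $T$ is uniform. Given $T$, the values $\omega(e)$ for $e\notin T$ are independent and uniform on $(-\frac12,\frac12)$.
\end{proposition}

\begin{proof}
By Lemma \ref{cell_lemma}, a point $J$ in the cell of $T$ is the unique shortest vector of $J+\Lambda$, and it determines every branch of $T$. Hence the cells are disjoint, and their union maps injectively to $\sC/\Lambda$.

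The fundamental cycles $C_e$ of $T$, for $e\notin T$, form a basis of $\Lambda$. They satisfy $\langle C_e,P\one_{e'}\rangle=\one\{e=e'\}$ for $e'\notin T$. So the vectors $P\one_{e'}$ form a basis of $\Lambda^*$. It follows that $-P$ maps $\Omega_T$ affinely and bijectively onto an open fundamental parallelepiped of $\Lambda^*$.

All cells therefore have the same volume. There are $|\Lambda^*/\Lambda|$ of them, so their union has full measure in $\sC/\Lambda$. Lemma \ref{invariant_lemma} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{line_theorem}]
Take $(T,\omega)$ from Proposition \ref{coupling_proposition}, and set $J=-P\omega$ and $k_\partial=J-b\in\Lambda$. Then $H(k_\partial+m)=\frac12\|J+m\|_2^2$, and the theorem follows from Lemma \ref{cell_lemma}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{wall_corollary}]
By Theorem \ref{line_theorem} and (T1), the line in (1) is the loop erasure of simple random walk stopped on leaving $V$. Its growth exponent is $5/4$ by \cite{K00,BM10}. Its scaling limit, as a curve up to reparametrization, is given by \cite[Theorem 1.1]{LSW04}.

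For (2), use the graph formed by the vertices and edges of $D$, with sink $y$, and let $\sS$ consist of the boundaries of the squares. Taking height differences across edges identifies integer functions having boundary values $0$ with $\Lambda$. After exchanging $x$ and $y$ if necessary, it identifies those having boundary values $\one_I$ with the integer flows of divergence $\one_x$. So the differences of $\phi^1-\phi^0$ form the unit flow along the branch of $T$ from $x$ to $y$. This proves the first two claims. By (T1) the differences of $\E[\phi^1-\phi^0]$ form a gradient. They sum to zero around each square, which says that $\E[\phi^1-\phi^0]$ is harmonic.
\end{proof}

The coupling also gives the energies. Write $\overline G_x(e)=\frac12(G_x(e^-)+G_x(e^+))$.

\begin{proposition}\label{energy_proposition}
Almost surely, for all $x\in V$,
\begin{equation}\label{energy_formula}
W(x)=\tfrac12G(x,x)-S(\overline G_x)+N(x),\qquad N(x)=\sum_{e\notin T}\omega(e)\nabla G_x(e).
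\end{equation}
Moreover $H(k)-H(k_\partial)\ge\langle W,\dv k\rangle$ for every integer flow $k$.
\end{proposition}

\begin{proof}
Lemma \ref{cell_lemma} shows that $W=U$, and gives the last claim. Thus $W(x)=\langle\nabla G_x,\omega\rangle$. If $u'$ denotes the parent of $u$ in $T$, the edges of $T$ contribute
\[
\frac12\sum_{u\in V}\big(G_x(u)-G_x(u')\big)=\sum_{u\in V}G_x(u)-\sum_{e\in T}\overline G_x(e).
\]
Hence $W(x)-\E[W(x)]=-S(\overline G_x)+N(x)$.

If $\dv k=\one_x$ then $Yk=\nabla G_x$, so $H(k)=\frac12G(x,x)+\frac12\|Pk+b\|_2^2$. As $k$ varies, $Pk$ runs over a coset of $\Lambda$. By Lemma \ref{invariant_lemma} the law of $\min\|Pk+b\|_2$ is the same for every coset. Therefore $\E[W(x)]=\frac12G(x,x)$.
\end{proof}

\section{Linear statistics of the tree}\label{statistics_section}
From now on the graph is $\sG_L$. For $f:E\to\R$ let $\Phi_f(s)=\log\E[e^{sS(f)}]$, so that $\Phi_f(0)=\Phi_f'(0)=0$. We also write $f$ for the operator of multiplication by $f$.

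\begin{lemma}\label{tilt_lemma}
Let $\tilde Y=e^{sf/2}Ye^{-sf/2}$, and let $Y_s$ be the orthogonal projection onto the range of $\tilde Y$. Then
\[
\Phi_f''(s)=\big\|(1-Y_s)[f,\tilde Y]Y_s\big\|_{\HS}^2,\qquad \|Y_s-Y\|\le2\|\tilde Y-Y\|.
\]
\end{lemma}

\begin{proof}
The derivative $\Phi_f''(s)$ is the variance of $S(f)$ for the tree with weights $c=e^{sf}$. By (T2) it equals
\[
\tr(f^2Y_s)-\tr(fY_sfY_s)=\|(1-Y_s)fY_s\|_{\HS}^2.
\]
The operator $\tilde Y$ is idempotent with the same range as $Y_s$, so $\tilde YY_s=Y_s$ and $(1-Y_s)\tilde Y=0$. This gives the first formula. It also gives
\[
(1-Y)Y_s=(1-Y)(\tilde Y-Y)Y_s,\qquad(1-Y_s)Y=(1-Y_s)(Y-\tilde Y).
\]
The bound follows from $Y_s-Y=Y_s(1-Y)-(1-Y_s)Y$.
\end{proof}

\subsection{Negligible functions}
The midpoints of the edges of $\Z^2$ form a square lattice of spacing $1/\sqrt2$. Extend $f$ by zero to this lattice, and let $\mathcal D(f)$ be the sum of $(f(e)-f(e'))^2$ over its neighboring pairs. Call $f$ \emph{negligible} if $\|f\|_\infty+\mathcal D(f)\ll1$.

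\begin{lemma}\label{negligible_lemma}
If $f$ is negligible then $\Var S(f)\ll n$. For any deterministic family of $O(L^4)$ negligible functions, $\max|S(f)|\ll n$ with high probability.
\end{lemma}

\begin{proof}
By Cauchy--Schwarz along lattice paths, $\sum_e(f(e+w)-f(e))^2\ll|w|^2\mathcal D(f)$. For $|s|\le1$, Lemmas \ref{tilt_lemma} and \ref{green_lemma} give
\[
\Phi_f''(s)\le\sum_{e,e'}Y(e,e')^2\big(f(e)-f(e')\big)^2e^{s(f(e)-f(e'))}\ll\sum_{0<|w|\le 6L}|w|^{-2}\ll n.
\]
Hence $\Prob(|S(f)|>t)\le2e^{O(n)-t}$, and a union bound finishes the proof.
\end{proof}

For $r\ge1$ and $R\le\delta(x)/4$ define the truncated logarithm
\[
\psi^x_{r,R}(e)=\frac1{2\pi}\max\Big(0,\ \log\frac{R}{\max(r,|e-x|)}\Big).
\]
It is nonnegative, and it vanishes identically if $R\le r$. For $r\le t\le R$ we have $\psi^x_{r,R}=\psi^x_{r,t}+\psi^x_{t,R}$.

\begin{lemma}\label{examples_lemma}
The following functions are negligible:
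\[
\psi^x_{r,R}\ \ (R\le4r),\qquad \psi^x_{r,R}-\psi^y_{r,R}\ \ (|x-y|\le r),\qquad \overline G_x-\psi^x_{1,\delta(x)/4}.
\]
\end{lemma}

\begin{proof}
All three are bounded, the last by Lemma \ref{green_lemma}. The first has increments $O(1/r)$ on $O(r^2)$ points.

The second has increments $O(1/r)$ within distance $4r$ of $x$, and $O(1/R)$ on the $O(R^2)$ points within distance $2r$ of the circle $|e-x|=R$. Its other increments are $O(r|e-x|^{-2})$.

For the third, Lemma \ref{green_lemma}(3) bounds the part of $\mathcal D$ within distance $\delta(x)/2$ of $x$. Outside distance $\delta(x)/8$ we have $G_x\le t$ with $t\ll1$, and
\[
\|\nabla\min(G_x,t)\|_2^2\le\langle\nabla\min(G_x,t),\nabla G_x\rangle\le t.
\]
This bounds the remaining part.
\end{proof}

\subsection{Gaussian estimates}
Let $\sF_B$ be the set of linear combinations of at most $B$ truncated logarithms, with coefficients in $[-B,B]$. Such functions can be as large as $n$. The next estimate nevertheless holds on a fixed interval of $s$.

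\begin{proposition}\label{laplace_proposition}
For $B\geq1$, $f\in\sF_B$ and $|s|\le1/(4B^2)$,
\[
\Phi_f(s)=\frac{s^2}2\Var S(f)+O_B(|s|^3n^2).
\]
\end{proposition}

\begin{proof}
For a center $x$, write $\rho=\max(1,|e-x|)$ and $\rho'=\max(1,|e'-x|)$. Put
\[
d_x(e,e')=\Big|\log\frac{\rho}{\rho'}\Big|,\qquad M_x(e,e')=\frac{d_x(e,e')\,e^{d_x(e,e')/4}}{(1+|e-e'|)^2}.
\]
We first show that
\begin{equation}\label{kernel_bounds}
\|M_x\|\ll1,\qquad\|M_x\|_{\HS}\ll n.
\end{equation}
The kernel $M_x$ is symmetric, and it satisfies
\[
M_x(e,e')\ll
\begin{cases}
\rho^{-1}(1+|e-e'|)^{-1},&\rho/2\le\rho'\le2\rho,\\
(\rho/\rho')^{1/2}\rho^{-2},&\rho'<\rho/2,\\
(\rho'/\rho)^{1/2}(\rho')^{-2},&\rho'>2\rho.
\end{cases}
\]
Each range contributes $O(1/\rho)$ to $\sum_{e'}M_x(e,e')/\rho'$, so Schur's test gives the operator bound. In $\|M_x\|_{\HS}^2$ the first range contributes $O(\sum_e\rho^{-2}n)=O(n^2)$. The second contributes $O(\sum_e\rho^{-2})=O(n)$, and so does the third, by symmetry. This proves \eqref{kernel_bounds}.

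Let $d$ be the maximum of the $d_x$, and $M$ the sum of the $M_x$, over the centers of the terms of $f$. Then $|f(e)-f(e')|\le B^2d(e,e')$, so
\[
e^{s(f(e)-f(e'))/2}-1\ll_B|s|\,d(e,e')\,e^{d(e,e')/8}.
\]
With Lemma \ref{green_lemma}(1) this gives the entrywise bounds
\[
\tilde Y-Y\ll_B|s|M,\qquad[f,Y]\ll_BM,\qquad[f,\tilde Y]-[f,Y]\ll_B|s|M.
\]
By Lemma \ref{tilt_lemma} and \eqref{kernel_bounds},
\[
\Big|\Phi_f''(s)^{1/2}-\Phi_f''(0)^{1/2}\Big|\le\big\|[f,\tilde Y]-[f,Y]\big\|_{\HS}+2\|Y_s-Y\|\,\big\|[f,Y]\big\|_{\HS}\ll_B|s|n.
\]
Also $\Phi_f''(0)\ll_Bn^2$. Hence $\Phi_f''(s)=\Phi_f''(0)+O_B(|s|n^2)$, and we integrate twice.
\end{proof}

\begin{lemma}\label{variance_lemma}
For $1\le r\le R\le\delta(x)/4$,
\[
\Var S(\psi^x_{r,R})=\frac{\log^2R-\log^2r}{16\pi^2}+O(n).
\]
\end{lemma}

This is proved in Appendix \ref{variance_appendix}. It implies that different scales, and well separated centers, are almost uncorrelated.

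\begin{lemma}\label{covariance_lemma}
Let $R,R'\le\min(\delta(x),\delta(y))/4$. Suppose that $x=y$ and $R'\le r$, or else that $R'\le|x-y|$. Then
\[
\Cov\big(S(\psi^x_{r,R}),S(\psi^y_{r',R'})\big)\ll n^{3/2}.
\]
\end{lemma}

\begin{proof}
We may assume $r<R$ and $r'<R'$. Let $x=y$ and $R'\le r$. For $t\le r$, apply Lemma \ref{variance_lemma} to the three terms of $\psi^x_{t,R}=\psi^x_{t,r}+\psi^x_{r,R}$. This shows that the statistics of the two summands have covariance $O(n)$. Since $\psi^x_{r',R'}=\psi^x_{r',r}-\psi^x_{R',r}$, the first case follows.

Now let $R'\le\rho:=|x-y|$. By Lemma \ref{examples_lemma}, up to negligible functions $\psi^y_{r',R'}$ equals $f'$ and $\psi^x_{r,R}$ equals $f_1+f_2$, where
\[
f'=\psi^y_{r',\min(R',\rho/4)},\qquad f_1=\psi^x_{r,\min(R,\rho/4)},\qquad f_2=\psi^y_{\max(r,\rho),R}.
\]
The negligible terms change the covariance by $O(n^{3/2})$, by Cauchy--Schwarz and Lemmas \ref{negligible_lemma} and \ref{variance_lemma}. The pair $f_2,f'$ falls under the first case. The supports of $f_1$ and $f'$ are at distance at least $\rho/2$, and both functions have $\ell^1$ norm $O(\rho^2)$. By \eqref{covariance} and Lemma \ref{green_lemma}(1), their statistics have covariance $O(1)$.
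\end{proof}

\section{Proof of Theorem \ref{dislocation_theorem}}\label{proof_section}
The main step is the following estimate.

\begin{proposition}\label{max_proposition}
For each $\epsilon>0$, with high probability
\[
(\gamma-\epsilon)n^{3/2}\le\max_{x\in V}S(\overline G_x)\le\max_{x\in V}|S(\overline G_x)|\le(\gamma+\epsilon)n^{3/2}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{dislocation_theorem}]
We have $G(x,x)\ll n$. Conditionally on $T$, Hoeffding's inequality gives $\Prob(|N(x)|>t)\le2e^{-2t^2/G(x,x)}$. So \eqref{energy_formula} shows that, with high probability, $W(x)=-S(\overline G_x)+O(n)$ for all $x$. Proposition \ref{max_proposition} now gives part (1), and also $\max|W|\le(\gamma+o(1))n^{3/2}$.

If $\mu<-\min W$, then some $k_x$ has smaller $H_\mu$ than every circulation. If $\mu>\max|W|$, then by Proposition \ref{energy_proposition} every integer flow $k$ with a dislocation satisfies
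\[
H_\mu(k)-H_\mu(k_\partial)\ge\sum_{x\in V}\big(\mu-|W(x)|\big)|\dv k(x)|>0.
\]
This proves part (2).

Finally, $\frac12G(0,0)=\frac n{4\pi}+O(1)$. Let $f=\psi^0_{1,\delta(0)/4}$. Both $N(0)$ and $S(\overline G_0)-S(f)$ are centered with variance $O(n)$. Proposition \ref{laplace_proposition} and Lemma \ref{variance_lemma} give $\Phi_f(4\pi t/n)\to t^2/2$ for each real $t$, which proves part (3).
\end{proof}

To prove Proposition \ref{max_proposition}, fix an integer $K\ge3$. Implied constants may depend on $K$. Set
\[
\ell_i=L^{i/K},\qquad\sigma_i=\frac{\sqrt{2i-1}}{4\pi K}\quad(1\le i\le K),\qquad\alpha=\frac2{\sqrt K},
\]
and put $\ell_0=1$, $\sigma_0=0$. As $K\to\infty$,
\begin{equation}\label{riemann_sum}
\sigma_K\to0,\qquad\alpha\sum_{i=1}^K\sigma_i\to\frac1{2\pi}\int_0^1\sqrt{2t}\,dt=\gamma.
\end{equation}
Let $m(x)$ be the largest $i$ with $\ell_i\le\delta(x)/4$, or $0$ if there is none. Note that $m(x)\le K-1$. Define
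\[
X_i(x)=\frac{S(\psi^x_{\ell_{i-1},\ell_i})}{\sigma_in^{3/2}}\qquad(1\le i\le m(x)),
\]
and set $X_i(x)=0$ for $i>m(x)$.

Apply Proposition \ref{laplace_proposition} with $s=n^{-1/2}$, together with Lemmas \ref{variance_lemma} and \ref{covariance_lemma}. For fixed real $t_i$ we obtain, uniformly in $x$,
\begin{equation}\label{joint_laplace}
\log\E\Big[\exp\Big(n\sum_{i\le m(x)}t_iX_i(x)\Big)\Big]=\frac n2\sum_{i\le m(x)}t_i^2+O(\sqrt n).
\end{equation}
In particular $\Prob(|X_i(x)|>3)\le e^{-9n/2+o(n)}$. The same bound holds for $S(\psi^x_{\ell_{m(x)},\delta(x)/4})/(\sigma_Kn^{3/2})$, since the numerator has variance at most $\sigma_K^2n^2+O(n)$. There are $O(e^{2n})$ vertices. Using Lemmas \ref{negligible_lemma} and \ref{examples_lemma}, we conclude that with high probability, for all $x$ and $i$,
\begin{equation}\label{decomposition}
|X_i(x)|\le3,\qquad\Big|n^{-3/2}S(\overline G_x)-\sum_{i=1}^K\sigma_iX_i(x)\Big|\le4\sigma_K.
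\end{equation}

\subsection{Proof of the upper bound}
We claim that with high probability
\begin{equation}\label{partial_sums}
\Big|\sum_{i=j}^KX_i(x)\Big|\le(K-j+1)\alpha\qquad\text{for all }x\in V,\ 1\le j\le K.
\end{equation}
The sum vanishes if $m(x)<j$. So fix $j\le m\le K-1$, and put $p=K-j+1\ge2$. Choose a maximal $\ell_{j-1}$-separated subset of $\{x:m(x)=m\}$. It has $O((L/\ell_{j-1})^2)=O(e^{2pn/K})$ points.

At each of these points the sum has at most $p-1$ nonzero terms. By \eqref{joint_laplace} and Markov's inequality, its absolute value exceeds $p\alpha-n^{-1/4}$ with probability at most
\[
\exp\Big(-\frac{p^2\alpha^2n}{2(p-1)}+o(n)\Big)=\exp\Big(-\frac p{p-1}\cdot\frac{2pn}K+o(n)\Big).
\]
Hence with high probability this happens at none of them.

Every other $x$ with $m(x)=m$ lies within $\ell_{j-1}$ of a chosen point $x'$. For $j\le i\le m$, the function $\psi^x_{\ell_{i-1},\ell_i}-\psi^{x'}_{\ell_{i-1},\ell_i}$ is negligible. By Lemma \ref{negligible_lemma}, with high probability all the differences $X_i(x)-X_i(x')$ are $O(n^{-1/2})$. This proves \eqref{partial_sums}.

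The $\sigma_i$ increase with $i$, so summation by parts gives
\[
\Big|\sum_{i=1}^K\sigma_iX_i(x)\Big|\le\sum_{j=1}^K(\sigma_j-\sigma_{j-1})(K-j+1)\alpha=\alpha\sum_{i=1}^K\sigma_i.
\]
The upper bound of Proposition \ref{max_proposition} follows from \eqref{decomposition} and \eqref{riemann_sum} on taking $K$ large.

\subsection{Proof of the lower bound}
Inside $\{\|x\|_\infty\le L/2\}$ choose $M\gg e^{4n/K}$ lattice squares of side $\lceil\ell_{K-2}\rceil$, at mutual distances greater than $3\ell_{K-2}$. For large $L$, all their points have $m(x)=K-1$. Call $x$ \emph{good} if $X_i(x)>\alpha$ for all $i\le K-2$.

Fix one square $A$, and let $Z$ be the number of good points in it. The size of $A$ is of order $e^{2(K-2)n/K}$. By \eqref{joint_laplace} and the G\"artner--Ellis theorem \cite[Theorem 2.3.6]{DZ98}, the vector $(X_i(x))_{i\le K-2}$ satisfies a large deviation principle with speed $n$ and rate function $|t|^2/2$. This holds along any sequence of points $x=x(L)$ in the squares, so the resulting bounds are uniform in $x$. As $\alpha^2/2=2/K$,
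\[
\E[Z]\ge|A|\,e^{-2(K-2)n/K-o(n)}=e^{-o(n)}.
\]

For $x,y\in A$, let $j\ge1$ be least with $|x-y|\le\ell_j$, so that $j\le K-1$. If both points are good, then the $K+j-3$ variables
\[
X_1(x),\dots,X_{K-2}(x),\ X_1(y),\dots,X_{j-1}(y)
\]
all exceed $\alpha$. When $j\ge2$ we have $\ell_{j-1}<|x-y|$, so Lemma \ref{covariance_lemma} applies to every pair from this list. Thus the analogue of \eqref{joint_laplace} holds for the whole list. Taking all coefficients equal to $\alpha$ gives
\[
\Prob(x\text{ and }y\text{ are good})\le e^{-2(K+j-3)n/K+o(n)}.
\]
There are $O(|A|\ell_j^2)=O(e^{2(K+j-2)n/K})$ pairs with a given $j$. Hence $\E[Z^2]\le e^{2n/K+o(n)}$, and by Cauchy--Schwarz
\[
\Prob(Z>0)\ge\frac{\E[Z]^2}{\E[Z^2]}\ge e^{-2n/K-o(n)}.
\]

The truncated logarithms are nonnegative, so $\{Z=0\}$ is a decreasing event. It depends only on the edges within distance $\ell_{K-2}$ of $A$, and these sets of edges are disjoint for different squares. By (T3), the probability that no square contains a good point is at most
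\[
\big(1-e^{-2n/K-o(n)}\big)^M\to0.
\]
At a good point, \eqref{decomposition} gives
\[
n^{-3/2}S(\overline G_x)\ge\alpha\sum_{i=1}^{K-2}\sigma_i-7\sigma_K.
\]
By \eqref{riemann_sum} the right side exceeds $\gamma-\epsilon$ when $K$ is large. This completes the proof of Proposition \ref{max_proposition}.

\appendix
\section{Variance of a truncated logarithm}\label{variance_appendix}

\begin{proof}[Proof of Lemma \ref{variance_lemma}]
Shift coordinates so that $x=0$. Write $\psi=\psi^0_{r,R}$, $\rho=\max(1,|e|)$, $\rho'=\max(1,|e'|)$ and $w=e'-e$. By \eqref{covariance} the variance is
\[
\frac12\sum_e\sum_{e'}Y(e,e')^2\big(\psi(e)-\psi(e')\big)^2,
\]
and $|\psi(e)-\psi(e')|\le|\log(\rho/\rho')|$.

If $|w|>\rho/4$ then $|w|\gg\max(\rho,\rho')$. By Lemma \ref{green_lemma}(1), these pairs contribute
\[
\ll\sum_e\sum_{e':\,\rho'\le\rho}\rho^{-4}\log^2(\rho/\rho')\ll\sum_e\rho^{-2}\ll n.
\]

Now restrict to $|w|\le\rho/4$. The inner sum is then $O(\rho^{-2}n)$, and it vanishes unless $r/2\le\rho\le2R$. The edges with $\rho$ within a factor $2$ of $r$ or of $R$ therefore contribute $O(n)$.

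For the remaining edges, $2r<\rho<R/2$, and Taylor expansion gives
\[
\psi(e')-\psi(e)=-\frac{e\cdot w}{2\pi\rho^2}+O\Big(\frac{|w|^2}{\rho^2}\Big).
\]
Let $e,e'$ be parallel to the axes $p,q$. By Lemma \ref{green_lemma}(2), the summand for $w\ne0$ is
\[
\frac{(\partial_p\partial_q\log|w|)^2\,(e\cdot w)^2}{16\pi^4\rho^4}+O\Big(\frac1{\rho^2|w|^3}+\frac1{\rho^3|w|}\Big).
\]
The error terms sum over $w$ to $O(\rho^{-2})$. For each $q$, the vector $w$ runs over a translate of $\Z^2$, and replacing the sum by an integral costs another $O(\rho^{-2})$. For either value of $p$ we have $\sum_q(\partial_p\partial_q\log|w|)^2=|w|^{-4}$. So the inner sum equals
\[
\frac1{16\pi^4\rho^4}\int_{1\le|w|\le\rho}\frac{(e\cdot w)^2}{|w|^4}\,dw+O(\rho^{-2})=\frac{\log\rho}{16\pi^3\rho^2}+O(\rho^{-2}).
\]
There are two edges per unit area. The variance is therefore
\[
\frac12\cdot2\int_r^R\frac{\log\rho}{16\pi^3\rho^2}\,2\pi\rho\,d\rho+O(n)=\frac{\log^2R-\log^2r}{16\pi^2}+O(n).\qedhere
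\]
\end{proof}

\end{document}
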